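\documentclass[twocolumn,prl,amsmath,amssymb]{revtex4}
\newcommand{\La}{\Lambda}
\newcommand{\sbkt}[1]{\langle#1\rangle}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}
\title{Nematic Order in the Spin-1 Bose-Hubbard Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $S=1$ Bose-Hubbard model with antiferromagnetic interaction $U_2>0$ has almost saturated spontaneous nematic order when the filling is large.
The hopping and the two interaction coefficients may take any positive values.
The order is present in the ground state in dimensions $d\ge2$, and up to a temperature proportional to the filling in $d\ge3$.
For $U_2=0$ and large filling, we show that SU(3)-ferromagnetism survives at nonzero temperatures in $d\ge3$.
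\end{abstract}

\maketitle

Spin-1 bosons in an optical lattice are expected to form ferromagnetic, spin-singlet, and nematic phases \cite{DZ}.
For an antiferromagnetic interaction, mean-field theory predicts the polar (or nematic) state \cite{Ho}, which carries no magnetic moment but selects an axis in spin space.

Katsura and Tasaki \cite{KT} determined the total spin and the degeneracy of the ground states of the $S=1$ Bose-Hubbard model on any finite connected lattice.
They found a unique singlet for $U_2>0$ and an even number of bosons, and an SU(3) multiplet for $U_2=0$ (see also \cite{EL}).
Yang and Katsura \cite{YK} obtained analogous results for $S=2$.
These theorems do not tell whether the singlet is ordered, and the magnetic structure for $U_2>0$ was left as a challenge in \cite{KT}.
Nematic order has been proved for some $S=1$ spin models by reflection positivity \cite{TTI,Ueltschi}, a property that the Bose-Hubbard model is not known to have.

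Here we determine this magnetic structure at large filling.
We prove that, for any $U_2>0$, spin rotation symmetry is spontaneously broken in the thermodynamic limit and the order is almost completely polar.
In three or more dimensions the order persists at nonzero temperatures, and so does the SU(3)-ferromagnetism at $U_2=0$.
We know of no earlier published proof of either statement.

Continuous symmetry breaking has recently been proved without reflection positivity of the Hamiltonian for the Heisenberg ferromagnet \cite{OAI} and for the half-filled Fermi-Hubbard model \cite{MS}.
Our proof owes three ideas to \cite{OAI}: treating the loops that miss the boundary as obstacles, testing for them on sparse sets, and using a determinant identity to estimate the return probability of a loop by a random walk.
The argument there also relies on stable polynomials tied to the loop weight two.
We have loop weight three, loops that reverse their direction in time, and a fluctuating density.
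We replace stability by a successive deletion of paths (Lemma~3), applied only to the outermost obstacles (Lemma~4).

\paragraph*{Definitions and main theorems:}
Let $\La$ be a cube in $\mathbb{Z}^d$, and let $\partial\La$ be the set of its sites that have a neighbor outside $\La$.
We denote by $a_{x,\sigma}$ the annihilation operator of a boson at $x$ with spin $\sigma\in\{+,0,-\}$, by $n_{x,\sigma}$ and $n_x=\sum_\sigma n_{x,\sigma}$ the number operators, and by $\bS_x$ the spin at $x$.
The Hamiltonian is that of \cite{KT} with uniform nearest-neighbor hopping,
\begin{align}
H={}&-t\sum_{|x-y|=1}\sum_\sigma a^\dagger_{x,\sigma}a_{y,\sigma}\notag\\
&+\sum_x\Bigl[U_0\frac{n_x(n_x-1)}{2}+U_2\Bigl\{\frac{\bS_x^2}{2}-n_x\Bigr\}\Bigr].
\end{align}
We fix arbitrary $t>0$, $U_0>0$, and $U_2\ge0$.

We work on the Fock space with $G=H-U_0\nu N$, where $N=\sum_xn_x$.
For large $\nu$ the mean number of bosons per site is $\nu+O(\sqrt{\nu\log\nu})$ (Lemma~1), so we call $\nu$ the filling.

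Let $N_\perp=\sum_x(n_{x,+}+n_{x,-})$.
We denote by $\sbkt{\cdots}_{\beta,q}$ the Gibbs state of $G+qN_\perp$, where $qN_\perp$ is the quadratic Zeeman term.
The case $\beta=\infty$ is defined as the limit at fixed $\La$.
The order parameter is the fraction of spin-0 bosons in an infinitesimal field,
\begin{equation}
r(\beta)=\liminf_{q\downarrow0}\,\liminf_{\La\uparrow\mathbb{Z}^d}
\Bigl(1-\frac{\sbkt{N_\perp}_{\beta,q}}{\sbkt{N}_{\beta,q}}\Bigr).
\end{equation}
At $q=0$ this fraction is exactly $1/3$ for every $\La$, by rotation invariance.

{\em Theorem 1}\/---Let $d\ge2$ and $U_2>0$.
For any $\epsilon>0$ there is $\nu_0$ such that $r(\infty)\ge1-\epsilon$ for all $\nu\ge\nu_0$.

At $q=0$ and $\beta=\infty$ the state is a mixture of the singlets (even $N$) or triplets (odd $N$) of \cite{KT}.
Theorem~1 says that an infinitesimal field turns it into a state in which almost every boson has spin 0 along one axis.
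This is nematic order, since a ferromagnetic state, whatever its direction, has a spin-0 fraction of at most $1/2$.
Some restriction on the parameters is to be expected, because at fixed even filling and small $t$ the ground state is a gapped perturbation of a product of singlets \cite[Theorem~4]{KT}.

{\em Theorem 2}\/---Let $d\ge3$ and $U_2\ge0$.
For any $\epsilon>0$ there are $\nu_0$ and $c>0$ such that $r(\beta)\ge1-\epsilon$ for all $\nu\ge\nu_0$ and all temperatures $\beta^{-1}\le c\nu$.

For $U_2=0$ this is spontaneous breaking of the SU(3) symmetry.

Both theorems follow from a local bound with a boundary condition in place of the field.
The {\em polar boundary condition}\/ is the compression of $G$ to the subspace in which all bosons on $\partial\La$ have spin 0.
We denote its Gibbs state by $\sbkt{\cdots}^{\rm p}_\beta$.

{\em Theorem 3}\/---Let $U_2\ge0$ and $\epsilon>0$.
There are $\nu_0$ and $A\ge1$ such that
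\begin{equation}
\sbkt{n_{x,+}+n_{x,-}}^{\rm p}_\beta\le\epsilon\nu
\label{main}
\end{equation}
for all $\nu\ge\nu_0$, all $\La$, and all $x\in\La$, provided that either $d\ge3$ and $\beta\ge2A/\nu$, or $d=2$ and $\beta$ is large enough depending on $\La$.

Below, $C$ denotes positive constants that depend only on $d,t,U_0,U_2$, and distances are measured in the maximum norm.

\paragraph*{Proof of Theorems 1 and 2:}
We start with a bound on the density, in a form that we shall need again.

{\em Lemma 1}\/---Take $G$ with the free or the polar boundary condition.
Double the hopping on any set of bonds, subtract $U_0(n_z-\nu)^2/4$ at any set of sites $z$, and add $qN_\perp$ with $q\ge0$.
For $\nu\ge2$ and $\beta\ge1/\nu$, the resulting Gibbs state satisfies $\sbkt{(n_z-\nu)^2}\le C\nu\log\nu$ for all $z$.

{\em Proof}\/---Let $h_z$ be the sum of the on-site terms at $z$ and the constant $U_0\nu^2/2$.
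Then $h_z\ge U_0(n_z-\nu)^2/4-Cn_z$.
In the state $\phi$ with $\lfloor\nu\rfloor$ spin-0 bosons, $\bS_z^2$ has expectation value $2\lfloor\nu\rfloor$, and so $h_z$ has expectation value at most $U_0/2$.
The hopping term on a bond $yz$ is bounded by $C(n_y+n_z)$, and the entropy of the site $z$ is at most $3+3\log(1+\sbkt{n_z})$.

Let $\Delta=\max_z\sbkt{(n_z-\nu)^2}$, and replace the state at a maximizing site by $\phi$.
This cannot lower the free energy.
By subadditivity of entropy,
\[
U_0\Delta/4\le C(\nu+\sqrt\Delta)+3\nu\log(1+\nu+\sqrt\Delta),
\]
which gives the claim. $\square$

Let $\cF(q)$ be the free energy of $G+qN_\perp$, and $\cF^{\rm p}$ that of the polar boundary condition.
Take the Gibbs state of $G$ and replace every boundary site by $\phi$.
The estimates just used give $\cF^{\rm p}\le\cF(0)+C|\partial\La|\nu\log\nu$.
Concavity of $\cF$, the variational principle, and \eqref{main} then yield
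\begin{align*}
q\sbkt{N_\perp}_{\beta,q}&\le\cF(q)-\cF(0)\le\cF^{\rm p}-\cF(0)+q\sbkt{N_\perp}^{\rm p}_\beta\\
&\le C|\partial\La|\nu\log\nu+q\epsilon\nu|\La|.
\end{align*}
This bound survives the limit $\beta\uparrow\infty$.
Since $\sbkt{N}_{\beta,q}\ge\nu|\La|/2$ for large $\nu$, we get $r(\beta)\ge1-2\epsilon$.
Thus Theorems~1 and 2 follow from Theorem~3, which occupies the rest of the proof.

\paragraph*{Random loops:}
We use a loop representation of the type developed in \cite{Toth,Ueltschi}.
Take the Cartesian basis of spin 1 and call its three states colors, with color 3 being the spin-0 state.
For two bosons $\bS_i\cdot\bS_j=P_{ij}-Q_{ij}$, where $P_{ij}$ exchanges their colors and $Q_{ij}=\sum_{\alpha,\alpha'}|\alpha\alpha\rangle\langle\alpha'\alpha'|$.
If they are on the same site, then $P_{ij}=1$.
Hence $G$ is the sum of the hopping, of $-U_2Q_{ij}$ for each pair on a common site, and of
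\[
W=\sum_x\bigl\{(U_0+U_2)n_x(n_x-1)/2-U_0\nu n_x\bigr\}.
\]

Let $K=\lfloor\beta\nu/A\rfloor\ge2$ and $\tau=\beta/K$, so that $A\le\nu\tau\le2A$.
Divide imaginary time into the windows $I_k=[k\tau,(k+1)\tau]$ with $k$ taken modulo $K$.
Insert the bosonic symmetrizer at each time $k\tau$, and expand each factor $e^{-\tau G}$ in the hopping and in $Q_{ij}$.
A term of the expansion is a configuration of the following objects.
\begin{itemize}
\item In each window, particles follow trajectories with nearest-neighbor {\em jumps}.
\item A {\em bar}\/ occurs at some time between two particles on one site. It joins their two lines from the past to each other, and likewise their two lines to the future.
\item At time $k\tau$ each site $x$ has a {\em gate}\/ $(x,k)$. This is a bijection between the $n_x(k\tau)$ lines that arrive and those that leave.
\end{itemize}
The lines close up into loops, and the color is constant along each loop.
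With the polar boundary condition, a loop that visits $\partial\La$ has color 3.
Let $L$ be the number of the other loops.
The weight of a configuration, with respect to Lebesgue measure for the times of jumps and bars, is
\begin{equation}
3^L\,t^{\#\text{jumps}}\,U_2^{\#\text{bars}}\,e^{-\int W\,ds}\prod_{x,k}\frac1{n_x(k\tau)!}.
\label{weight}
\end{equation}
We write $\Prob$ and $\Ex$ for the corresponding probability and expectation.
The left-hand side of \eqref{main} equals $2/3$ times the mean number of lines through the gate $(x,0)$ whose loops avoid $\partial\La$.

A {\em wire}\/ is a part of a loop between two successive gates.
It lies in a single window.
A {\em cell}\/ is a pair $c=(x,k)$ of a site and a window, and it is {\em interior}\/ if $x\in\La\setminus\partial\La$.
Given an integer $M$, we call an interior cell {\em sound}\/ if the following hold in $I_k$.
\begin{itemize}
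\item[(i)] At least $2M$ wires without jumps join the gates $(x,k)$ and $(x,k+1)$.
\item[(ii)] If $U_2>0$, each of these two gates is joined to itself by at least $M$ wires without jumps.
\item[(iii)] For each neighbor $y$ of $x$, at least $8M$ wires contain exactly one jump, and this jump is across the bond $xy$.
\end{itemize}

{\em Lemma 2}\/---For any $M$ and $\delta>0$ there are $A$ and $\nu_0$ with the following property.
If $\nu\ge\nu_0$ and $F$ is a set of interior cells at mutual distances at least 7, then $\Prob(\text{no cell of $F$ is sound})\le\delta^{|F|}$.

{\em Proof}\/---Call a particle {\em idle}\/ if it has no jump or bar in the window.
Call a point on a line at site $z$ {\em anchored}\/ if it lies on a wire without jumps.
Put $\zeta=e^{-7U_2A}/2$.
For a cell $(x,k)$, consider the following conditions in $I_k$, where $z$ runs over $x$ and its neighbors.
\begin{itemize}
\item[(a)] $|n_z-\nu|\le\nu/10$ at all times, and at most $\sqrt\nu$ jumps start or end at $z$.
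\item[(b)] At $z$ there are at most $4U_2\nu^2\tau$ bars and at least $\zeta\nu$ idle particles.
\item[(c)] The points at $z$ that are not anchored have total duration at most $\nu\tau/100$.
\end{itemize}
For large $\nu$, (b) implies (i).

List (a), (b), (c), (ii), (iii) in this order, counting each position of $z$ or $y$ relative to $x$ separately.
This gives $p\le C$ conditions.
We show, for each of them, that the probability that all cells of $F$ violate it but satisfy the earlier ones is at most $\delta_1^{|F|}$.
Here $\delta_1$ is arbitrarily small if first $A$ and then $\nu$ are taken large.
This suffices: if no cell is sound, then at least $|F|/p$ cells have the same first violation, which has probability at most $p(2\delta_1^{1/p})^{|F|}$.

{\em Condition (a).}
Let $J_c$ be the number of jumps at $z$ in $I_k$, and put
\[
\xi_c=\frac{U_0}{4}\int_{I_k}(n_z-\nu)^2ds+J_c\log2 .
\]
Then $\Ex\exp(\sum_{c\in F}\xi_c)=\Tr\prod_ke^{-\tau G_k}/\Tr e^{-\beta G}$, where each $G_k$ is a Hamiltonian of the kind treated in Lemma~1.
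Let $\sbkt{\cdots}_k$ be its Gibbs state.
H\"older's inequality for traces and the Peierls-Bogoliubov inequality bound this ratio by
\[
\prod_k\Bigl(\frac{\Tr e^{-\beta G_k}}{\Tr e^{-\beta G}}\Bigr)^{1/K}
\le e^{\tau\sum_k\sbkt{G-G_k}_k}\le\nu^{CA|F|}.
\]
If (a) fails, then either $J_c>\sqrt\nu$, or $|n_z-\nu|\ge\nu/20$ throughout $I_k$.
In both cases $\xi_c\ge\sqrt\nu/2$ for large $\nu$.
So we may take $\delta_1=\nu^{CA}e^{-\sqrt\nu/2}$.

{\em Condition (b).}
If $U_2=0$, it follows from (a).
Otherwise fix the trajectories and the gates.
Adding a bar changes $L$ by at most one, so the conditional intensity of bars is at most $3U_2$ per pair on a common site.
A point process whose conditional intensity is bounded in this way is stochastically dominated by the Poisson process with that intensity \cite{GK}.
Since violation of (b) is an increasing event, we may use the Poisson process, for which different cells are independent.

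By (a), the mean number of bars at $z$ is at most $2U_2\nu^2\tau$.
At least $0.8\nu$ particles stay at $z$, and each is idle with probability at least $2\zeta$.
One more bar changes the number of idle particles by at most two.
By the Poincar\'e inequality for Poisson processes \cite{LP}, the variance of this number is therefore at most four times the mean number of bars.
Chebyshev's inequality gives $\delta_1=O(1/\nu)$ at fixed $A$.

For the remaining conditions we count modifications of the configuration.
Suppose that every configuration of the event can be modified, independently in each cell of $F$, in a set of ways of total weight at least $w$ per cell.
The weight of a modification is the factor by which it multiplies \eqref{weight}, apart from $3^L$.
Suppose also that each modification changes $L$ by at most one, and that the ways to undo it have total measure at most $w'$ per cell.
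Comparing total weights then gives $\delta_1=3w'/w$.

{\em Condition (c).}
Choose a time $s$, a line at $z$ that is not anchored at time $s$, and an idle particle at $z$.
Exchange the futures of these two particles after $s$.
This preserves \eqref{weight} apart from $3^L$, and $w\ge\zeta\nu^2\tau/100$.

To undo the operation at a given $s$, we must identify the two lines.
There are two cases.
If the first line belonged to a loop with no gate and no jump, that loop has been spliced into the idle wire.
The two lines are then the first and the last passage of one wire through time $s$, which leaves at most $2\nu$ choices.
Otherwise the first line led, in one of its two directions, to a jump before it met a gate.
Follow the new loop from that jump into the site $z$ until it meets a gate.
Its last passage through time $s$ is one of the two lines, and there are at most $2\nu$ choices for the other.
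As there are at most $\sqrt\nu$ jumps, $w'\le5\nu^{3/2}\tau$.
Thus $\delta_1=C/(\zeta\sqrt\nu)$.

{\em Condition (ii).}
Call a bar simple if its two particles have no other jump or bar in the window.
A simple bar joins each of the two gates to itself.
So if (ii) fails, there are fewer than $M$ simple bars at $x$.
Insert a bar between two idle particles.
Then $w\ge U_2\tau\zeta^2\nu^2/4$ and $w'\le M$, and $\delta_1=O(1/\nu)$ at fixed $A$ and $M$.

{\em Condition (iii).}
Fix $\lambda\in(0,1/10]$ with $8\lambda U_2\le1/100$.
Let $g_z(s)$ be the number of particles at $z$ that are anchored at time $s$ and have no jump or bar in $[s,s+\lambda/\nu]\cap I_k$.
By (a), (b), and (c), for large $\nu$,
\[
\int_{I_k}(n_z-g_z)\,ds\le\frac{\nu\tau}{100}+\frac\lambda\nu\bigl(8U_2\nu^2\tau+\sqrt\nu\bigr)\le\frac{3\nu\tau}{100}.
\]
Hence the times $s\le(k+1)\tau-\lambda/\nu$ at which both $g_x(s)$ and $g_y(s)$ are at least $\nu/2$ have measure at least $\tau/2$.

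Choose such an $s$, a particle counted by $g_x(s)$, a particle counted by $g_y(s)$, and $s'\in(s,s+\lambda/\nu)$.
Let the first particle jump to $y$ at time $s$ and the second jump to $x$ at time $s'$, and exchange their futures after $s'$.
The occupation numbers change only in $(s,s')$, so $\int W\,ds$ increases by at most $2(U_0+U_2)\lambda$.
Therefore
\[
w\ge\frac\tau2\cdot\frac\lambda\nu\cdot\frac{\nu^2}{4}\cdot t^2e^{-2(U_0+U_2)\lambda}\ge\frac AC .
\]
The operation turns two wires without jumps into two wires of the kind counted in (iii), and it changes no other wire.
If (iii) was violated, there are at most $8M+1$ such wires afterwards, so $w'\le(8M+1)^2$.
Thus $\delta_1=CM^2/A$. $\square$

\paragraph*{Escape to the boundary:}
We now turn a configuration into a directed graph.
Remove all parts of the loops that lie on $\partial\La$.
What remains are closed loops and open strands.
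If $U_2>0$, orient each of them independently by a fair coin.
If $U_2=0$, orient them all forward in time.

Each interior gate $(x,k)$ splits into two vertices $(x,k,\pm)$, which carry the lines oriented forward and backward in time.
(For $U_2=0$ we keep only the first.)
One further vertex $\partial$ receives all the loose ends.
The oriented wires, cut at the boundary, are the edges.
We write $e^-$ and $e^+$ for the tail and the head of an edge $e$.

Every vertex other than $\partial$ has equal in-degree and out-degree.
A {\em routing}\/ is a choice, at each such vertex, of a bijection from incoming to outgoing edges.
It splits the edges into cycles and trails from $\partial$ to $\partial$.
The number of open strands does not depend on the gates.
Hence, given everything except the interior gates, and given the orientations of the edges, \eqref{weight} shows that a routing has probability proportional to
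\begin{equation}
\theta^{\#\text{cycles}},
\label{theta}
\end{equation}
where $\theta=3/2$ if $U_2>0$ and $\theta=3$ if $U_2=0$.

Let $B$ be the set of edges that lie on cycles.
For a real function $u$ on the vertices with $u(\partial)=0$, put
\[
\cD_B(u)=\sum_{e\notin B}\{u(e^+)-u(e^-)\}^2 .
\]
The next lemma holds for any finite directed multigraph with this degree condition and the law \eqref{theta}, with $1\le\theta\le3$.
It says that edges which are well connected to $\partial$ outside $B$ are unlikely to lie in $B$.

{\em Lemma 3}\/---Let $T$ be a set of $m$ edges, and let $\kappa>0$.
The probability that $T\subset B$ and that
\begin{equation}
\Bigl(\sum_{e\in T}|u(e^+)|\Bigr)^2\le\kappa m\,\cD_B(u)\quad\text{for all $u$}
\label{cond}
\end{equation}
is at most $(324\kappa)^{m/4}$.
The same holds with tails in place of heads.

{\em Proof}\/---The last statement follows by reversing all edges.
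We may assume that $\kappa\le1/4$ and that no edge of $T$ touches $\partial$.

Condition on the cycles that miss $T$, and delete them.
At most $m$ cycles remain, so we lose at most a factor $\theta^m$ if we make the remaining routing uniform.
Cut each edge of $T$ into a {\em sink edge}, which leaves $e^-$, and a {\em source edge}, which enters $e^+$.
The routing is now uniform among the acyclic routings of the cut graph.
If $T\subset B$, every trail that starts with a source edge ends with a sink edge.

We first compute the probability of this for one source edge $e$, by a version of the determinant identity of \cite{OAI}.
Consider the random walk that leaves each vertex along a uniformly chosen outgoing edge.
Let $u(v)$ be the probability that it takes a sink edge before reaching $\partial$, when started from $v$.
We claim that the trail from $e$ ends with a sink edge with probability $u(e^+)$.

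Take a uniform routing, not necessarily acyclic.
Let $\Pi_{ff'}=1$ if the edge $f$ is routed to $f'$, and $\Pi_{ff'}=0$ otherwise.
Its mean $\bar\Pi$ is the transition matrix of the walk on edges.
For any fixed matrix $Z$,
\begin{equation}
\Ex\det(Z-\Pi)=\det(Z-\bar\Pi).
\label{det}
\end{equation}
To see this, expand in the minors of the block of $\Pi$ belonging to one vertex.
Minors of size at least two have mean zero, because exchanging two rows preserves the law.
They also vanish for the mean block, which has rank one.
So this block can be replaced by its mean, and we repeat this for every vertex.

Now $\det(1-\Pi)$ is the indicator that the routing is acyclic.
Let $J_{fe}=1$ for all sink edges $f$, with all other entries zero.
Then $\det(1-J-\Pi)$ is the indicator that the routing is acyclic and the trail from $e$ does not end with a sink edge.
Since $J$ has rank one,
\[
\det(1-J-\bar\Pi)=\det(1-\bar\Pi)\{1-u(e^+)\}.
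\]
Together with \eqref{det} this proves the claim.

Next we bound the energy of $u$.
Put $u=1$ at the heads of sink edges, and $u=0$ at $\partial$ and at vertices with no edges.
At each other vertex, $u$ is the mean of $u(f^+)$ over the outgoing edges $f$.
Summing over the edges $f$ that leave these vertices, and using the equality of in-degree and out-degree, we get
\[
\sum_f\{u(f^+)-u(f^-)\}^2=\#\{\text{sink edges}\}-\sum_{f'}u(f'^+)^2,
\]
where $f'$ runs over the source edges and the edges leaving $\partial$.
Therefore the sum of $\{u(f^+)-u(f^-)\}^2$ over all uncut edges is at most $m$.

Finally, reveal the trails one at a time.
At each step choose an unused source edge uniformly at random, reveal its trail, and delete that trail.
The remaining routing is again uniform among the acyclic routings of the remaining graph, so the two facts above apply at every step.

Call the current graph {\em conducting}\/ if \eqref{cond} holds with $\cD_B$ replaced by the sum over its uncut edges.
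This property depends only on what has been revealed.
On the event of the lemma all deleted and cut edges lie in $B$, so the graph is conducting at every step.
In a conducting graph, $\sum_{e\in T}u(e^+)\le m\sqrt\kappa$.
During the first $\lceil m/2\rceil$ steps more than $m/2$ source edges remain.
At each of these steps the next trail therefore ends with a sink edge with conditional probability at most $2\sqrt\kappa$, if the graph is conducting.
The probability in the lemma is thus at most $\theta^m(2\sqrt\kappa)^{m/2}\le(324\kappa)^{m/4}$. $\square$

\paragraph*{Outermost obstacles:}
We next find obstacles to which Lemma~3 applies.
If $d\ge3$ we use only the cells $(x,0)$ with $x\in\mathbb{Z}^d$, and put $D=d$.
If $d=2$ we use the cells $(x,k)$ with $x\in\mathbb{Z}^2$, and put $D=3$.
In the latter case everything below takes place within a distance of $k=0$ that depends only on $\La$, so the periodicity in $k$ plays no role for large $\beta$.
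In both cases the cells form $\mathbb{Z}^D$ with $D\ge3$.
The constants in this section depend only on $d$.

The vertices of an interior cell $(x,k)$ are those of the gates $(x,k)$ and $(x,k+1)$.
Any other cell is {\em exterior}, and its only vertex is $\partial$.

A {\em bundle}\/ is a set of $M$ edges with a common tail and a common head.
For each sound cell $c$ we select, by the pigeonhole principle, one bundle from (i), two from (ii) if $U_2>0$, and one from (iii) for each neighbor.
The selection depends only on the oriented wires.
A wire in (ii) joins the two vertices of its gate.
Hence the bundles of $c$ form a connected graph, which contains all vertices of $c$ and at least one vertex of every adjacent cell.

A bundle is {\em closed}\/ if more than half of its edges lie in $B$, and {\em open}\/ otherwise.
A cell is {\em good}\/ if it is exterior, or if it is sound and all its bundles are open.
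Otherwise it is {\em bad}.

Fix $u$ with $u(\partial)=0$.
For a sound cell $c$, let $\cE(c)$ be $C/M$ times the part of $\cD_B(u)$ that comes from the bundles of $c$.
We choose $C$ so that $u$ differs by at most $\sqrt{\cE(c)}/2$ between any two vertices joined by a path of open bundles of $c$.
Put $\cE(c)=0$ for the other cells, and $\cE(X)=\sum_{c\in X}\cE(c)$ for a set $X$ of cells.
The total of $\cE$ is at most $C\cD_B(u)/M$.
For a good cell, let $\bar u(c)$ be the value of $u$ at a fixed vertex of $c$.
Adjacent good cells then satisfy $|\bar u(c)-\bar u(c')|^2\le\cE(c\cup c')$.

We use a hierarchy of blocks and binary trees of a kind familiar from percolation theory \cite{Gacs}.
Fix $\ell\ge100$ so large that
\[
\gamma=D(D+1)2^D\ell^{2-D}\le1/8 .
\]
This is where $D\ge3$ is needed.
Partition the cells into nested cubes of side $\ell^n$, called $n$-blocks, and give the $n$-blocks integer coordinates.
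Let $X^{(j)}$ be the cube of $(2j+1)^D$ blocks centered at a block $X$.

An $(n+1)$-block $X$ is {\em good}\/ if the bad $n$-blocks in $X^{(1)}$ fit into a cube of $20^D$ $n$-blocks, and {\em bad}\/ otherwise.
The {\em core}\/ of a good $X$ is the set of $n$-blocks in $X$ that share no coordinate with any of these bad blocks.
It is a product set whose factors have at least $\ell/2$ elements each.
Let $\bar u(X)$ be the average of $\bar u$ over the core.

We claim that adjacent good $n$-blocks satisfy
\begin{equation}
|\bar u(X)-\bar u(X')|^2\le\gamma^n\cE(X\cup X').
\label{adj}
\end{equation}
This holds for $n=0$.
For two adjacent good $(n+1)$-blocks, choose one block uniformly from each core, and join the two by changing their coordinates one after another.
Every block on this path shares a coordinate with an endpoint, so it is good.
The path has at most $(D+1)\ell$ steps, and uses any given step with probability at most $(2/\ell)^{D-1}$.
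The Schwarz inequality and \eqref{adj} for $n$ then give \eqref{adj} for $n+1$.
The same paths show that any two blocks of one core are joined by good blocks.

Fix an interior cell $o=(x,0)$.
Take $n_*\ge1$ with $\ell^{n_*}$ at least the side of $\La$.
Let $X_*$ be the $n_*$-block containing $o$, shifted by four blocks in a spatial direction.
A bad $n$-block has a bad cell within distance $2\ell^n$.
Hence $X_*$ is good.
Also $\bar u(X_*)=0$ and $o\in X_*^{(4)}$.

We define {\em linked}\/ blocks from the top down.
The block $X_*$ is linked.
An $n$-block is linked if, for some linked $(n+1)$-block $Y$, a path of good $n$-blocks inside $Y^{(4)}$ joins it to the core of $Y$.
For $n<n_*$, a bad $n$-block adjacent to a linked one is called {\em exposed}.

A vertex is {\em attached}\/ to a sound cell $c$ if a path of open bundles of $c$, possibly empty, joins it to a vertex of a linked cell equal or adjacent to $c$.
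A set of cells is {\em sparse}\/ if, for every $n\ge0$, each ball of radius $2\ell^n$ contains at most $2^n$ of them.

{\em Lemma 4}\/---(1) If an $(n+1)$-block $X$ is exposed, then $X^{(5)}$ contains two exposed $n$-blocks that differ by at least 20 in some coordinate.

(2) If $\cL$ is a sparse set of sound cells and the vertex $v_c$ is attached to $c$ for each $c\in\cL$, then
\[
\Bigl(\sum_{c\in\cL}|u(v_c)|\Bigr)^2\le\frac CM\,|\cL|\,\cD_B(u)\quad\text{for all $u$}.
\]

{\em Proof}\/---(1) Let $Y$ be a linked block adjacent to $X$, so that $X^{(1)}\subset Y^{(4)}\subset X^{(5)}$.
Suppose that the exposed $n$-blocks in $Y^{(4)}$ fit into a cube $R$ of $20^D$ blocks.
The set $Y^{(4)}\setminus R$ is connected and meets the core of $Y$.
It contains no bad block, since the first bad block on a path from the core would be exposed.
Then $X$ is good, which is a contradiction.

(2) Let $X_0$ be the linked cell in the definition of attachment.
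There are linked blocks $X_1,\dots,X_{n_*}=X_*$ such that good $j$-blocks inside $X_{j+1}^{(4)}$ join $X_j$ to every block of the core of $X_{j+1}$.
These paths can be taken self-avoiding, with at most $(9\ell)^D$ steps.
By \eqref{adj},
\[
|\bar u(X_j)-\bar u(X_{j+1})|\le C\gamma^{j/2}\,\cE\bigl(X_{j+1}^{(4)}\bigr)^{1/2}.
\]
The cube $X_{j+1}^{(4)}$ lies in the ball $b_j(c)$ of radius $11\ell^{j+1}\le2\ell^{j+2}$ about $c$.
Since $\bar u(X_*)=0$, we obtain
\[
|u(v_c)|\le C\sum_{j\ge0}\gamma^{j/2}\,\cE(b_j(c))^{1/2}.
\]
By sparseness each cell lies in at most $2^{j+2}$ of the balls $b_j(c)$.
Summing over $c$ with the Schwarz inequality gives
\[
\sum_{c\in\cL}|u(v_c)|\le C\Bigl(\frac{|\cL|\,\cD_B(u)}{M}\Bigr)^{1/2}\sum_{j\ge0}(2\gamma)^{j/2},
\]
and the series converges. $\square$

\paragraph*{Proof of Theorem 3:}
Suppose that $o$ is not linked.
Descend from $X_*$ through the blocks that contain $o$, and stop at the first one that is not linked.
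We find an $n<n_*$ and a linked $(n+1)$-block $Y$ such that $Y^{(4)}$ contains both $o$ and a bad $n$-block.
Then $Y^{(4)}$ also contains an exposed $n$-block.
For each $n$ this block has at most $(19\ell)^D$ possible positions.

By Lemma~4(1), it is the root of a binary tree of exposed blocks whose $m=2^n$ leaves are cells.
There are at most $(11\ell)^{2Dm}$ such trees with a given root.
The leaves below a $j$-block lie within distance $6\ell^j$ of it.
Hence leaves below two sibling $j$-blocks are at least $7\ell^j$ apart.
The leaves thus form a sparse set with mutual distances at least 7.

Fix one such tree.
We bound the probability that all its leaves are exposed.
By Lemma~2, the probability that at least half of them are not sound is at most $2^m\delta^{m/2}$.

A sound exposed cell has a closed bundle, and its bundles form a connected graph that contains a vertex of the adjacent linked cell.
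So it has a closed bundle whose head or tail is attached to it.
Therefore, if at least half of the leaves are sound, there is a set $\cL$ of at least $m/4$ leaves, each with a closed bundle, for which either all the heads or all the tails are attached.

Condition on the directed graph, and fix $\cL$, the bundles, and the choice between heads and tails.
There are at most $C^m$ possibilities.
Form $T$ by taking one edge from each of these bundles, uniformly and independently of the routing.
On the event in question, $T\subset B$ with probability at least $2^{-m}$.
By Lemma~4(2), the condition \eqref{cond}, or its version for tails, holds on this event with $\kappa=C/M$.
For large $M$, Lemma~3 bounds the probability of the event by $2^m(C/M)^{m/16}$.

Summing over trees and over $n$, we get, for small $\delta$ and large $M$,
\begin{align}
\Prob(o\text{ is not linked})&\le\sum_{n\ge0}\bigl\{C(\delta^{1/2}+M^{-1/16})\bigr\}^{2^n}\notag\\
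&\le C'(\delta^{1/2}+M^{-1/16}),
\label{link}
\end{align}
where $C$ and $C'$ depend only on $d$.

Each line through the gate $(x,0)$ corresponds to an edge $e$ whose head is a vertex of $o$.
Its loop avoids $\partial\La$ exactly when $e\in B$.
If $o$ is linked, then $e^+$ is attached to $o$.
Lemma~4(2) and Lemma~3 with $T=\{e\}$ show that, given the directed graph, the probability that $e\in B$ and $o$ is linked is at most $CM^{-1/4}$.
Using the Schwarz inequality and Lemma~1 for the event that $o$ is not linked, we conclude that
\[
\sbkt{n_{x,+}+n_{x,-}}^{\rm p}_\beta\le C\nu\bigl\{M^{-1/4}+\Prob(o\text{ is not linked})^{1/2}\bigr\}.
\]
By \eqref{link} we can choose $M$ and $\delta$ so that this is at most $\epsilon\nu$.
We then choose $A$ and $\nu_0$ from Lemma~2.
This proves \eqref{main} for interior sites, and on $\partial\La$ it is trivial.

\paragraph*{Some extensions:}
The proof does not use translation invariance.
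The three theorems remain valid if the nearest-neighbor hopping amplitudes take arbitrary values in a fixed interval $[t_1,t_2]$ with $t_1>0$, and if a uniformly bounded on-site potential is added.
Only the constants in Lemmas~1 and 2 change.

The number of colors also enters only through the constants and through $\theta$.
The same proof therefore applies to bosons of any integer spin $S\ge1$ with the pair interaction $U_0+U_2(1-Q_{ij})$, where $Q_{ij}$ is $2S+1$ times the projection onto the singlet.
For $S=2$ this is the SO(5)-symmetric line on which the ground states were determined in \cite{YK}.

\paragraph*{Discussions:}
We have shown that the finite-volume singlets of \cite{KT} give rise, at large filling, to almost saturated nematic order in the thermodynamic limit.
No relation between $t$, $U_0$, and $U_2$ is needed.
The mechanism is that many bosons meet on each site, where Bose symmetry reconnects their world lines at random.
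A loop then escapes to the boundary much as a transient random walk does.

We have established the order through its response to a boundary condition or an infinitesimal field, in the grand-canonical ensemble.
We have not proved a lower bound on the two-point nematic correlation in the symmetric state, nor Bose-Einstein condensation.
Our argument also leaves open small fillings, and nonzero temperatures for $U_2<0$.

\end{document}
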